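\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
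\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Abelian and $p$-adic Multipliers of Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex rational map whose multipliers lie in the maximal abelian extension of a number field is a power map, a Chebyshev map or a Latt\`es map. This extends Huguin's theorem on multipliers in a number field. We also classify the maps with algebraic coefficients whose multipliers lie in a finite extension of $\Q_p$. Besides the three families above, they are the maps whose Berkovich Julia set lies in the projective line over a finite extension of $\Q_p$, and the maps with purely inseparable potential good reduction. This is a $p$-adic counterpart of the theorem of Eremenko and van Strien on real multipliers.
\end{abstract}

\maketitle

\section{Introduction}

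This paper concerns the field generated by the multipliers of a rational map $f\in\C(z)$ of degree $d\ge2$. The \emph{multiplier} of a periodic point $x$ of period $n$ is the number $(f^n)'(x)$. We call $f$ \emph{exceptional} if it is conjugate to a power map $z^{\pm d}$, a Chebyshev map $\pm T_d$ or a Latt\`es map. The multipliers of an exceptional map are integers of an imaginary quadratic field~\cite{milnor}.

Milnor conjectured that a map with multipliers in $\Z$ is exceptional. Ji and Xie~\cite{jixie} proved this, and Huguin~\cite{huguin} showed that it is enough for the multipliers to lie in a number field. Ji, Xie and Zhang~\cite{jxz} reached the same conclusion when only their absolute values lie in a number field; see also \cite{lengths} for finitely generated fields. These results leave open the case of infinite algebraic extensions of $\Q$, where some restriction is needed. Indeed, Eremenko and van Strien~\cite{evs} proved that $f$ has real multipliers if and only if it is a flexible Latt\`es map or its Julia set lies in a circle. Thus the nonexceptional map $z^2-3$ has totally real multipliers.

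We solve the problem for two classical kinds of infinite extensions: the abelian ones, and those with finite degree at a $p$-adic place. Write $\Kab$ for the maximal abelian extension of a number field $K$.

\begin{introtheorem}\label{theo:abelian}
Let $K$ be a number field and let $f\in\C(z)$ have degree $d\ge2$. If all the multipliers of $f$ lie in $\Kab$, then $f$ is exceptional.

More precisely, if $f$ is nonexceptional and its multipliers are algebraic, then it has infinitely many cycles whose period $n$ and multiplier $\lambda$ satisfy
\[[\Kab(\lambda):\Kab]\ge d^{\,n/50}.\]
\end{introtheorem}

Since quadratic fields lie in cyclotomic fields, we obtain a characterization.

\begin{introcorollary}\label{cor:cyclotomic}
A rational map of degree $\ge2$ is exceptional if and only if each of its multipliers lies in a cyclotomic field.
\end{introcorollary}

For points, rather than multipliers, abelian extensions were treated recently by Ferraguti and Pagano~\cite{ferpag}, who consider preperiodic points and points of small canonical height, and by Ji, Song and Xie~\cite{jsx}, who consider backward orbits. The hypothesis of Theorem~\ref{theo:abelian} does not place the periodic points in $\Kab$, because the absolute Galois group of $\Kab$ may rotate a cycle, or exchange cycles with the same multiplier. For this reason we need estimates for points whose degree over $\Kab$ grows with the period.

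For the second result, fix a prime $p$ and an embedding $\Qbar\to\C_p$. We denote by $\cJ_f$ the Julia set of $f\in\Qbar(z)$ in the Berkovich projective line over $\C_p$.

\begin{introtheorem}\label{theo:padic}
Let $f\in\Qbar(z)$ have degree $\ge2$. The multipliers of $f$ lie in a common finite extension of $\Q_p$ if and only if one of the following holds:
\begin{enumerate}
\item $f$ is exceptional.\label{item:exc}
\item $\cJ_f\sub\PP(L)$ for a finite extension $L$ of $\Q_p$.\label{item:alg}
\item $f$ is conjugate to a map with good and purely inseparable reduction.\label{item:frob}
\end{enumerate}
\end{introtheorem}

Case~(\ref{item:alg}) takes the place of the circles in the theorem of Eremenko and van Strien. Such Julia sets were studied by Trucco~\cite{trucco} for tame polynomials, and they appear in the work of Pottmeyer~\cite{pottmeyer} on totally $p$-adic points of small height. Case~(\ref{item:frob}) has no real analogue. It contains, for instance, the map $z^2+2$ at $p=2$. Our proof is global, and we make no claim about maps with transcendental coefficients.

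\subsection{Outline of the paper}

Section~\ref{sec:background} collects the results that we quote.

In Section~\ref{sec:level} we show that many periodic points of a nonexceptional map are almost determined by their multiplier.

In Section~\ref{sec:frobenius} we show that, at a place of good reduction, there are few periodic points on which the conjugates of a Frobenius element act in only a few ways. Theorem~\ref{theo:abelian} follows in Section~\ref{sec:abelian} by comparing the two counts.

Section~\ref{sec:padic} treats the places of bad reduction and contains the proof of Theorem~\ref{theo:padic}.

\section{Background}\label{sec:background}

\subsection{Notation}

We regard $\Qbar$ as a subfield of $\C$. Unless stated otherwise, $f$ has degree $d\ge2$ and coefficients in a number field $K$. The group $G_K=\Gal(\Qbar/K)$ carries its Haar probability measure. We write $\Fix_n$ for the set of fixed points of $f^n$ in $\PP(\Qbar)$, so that $\abs{\Fix_n}\le d^n+1$. For $x\in\Fix_n$ put $\lambda_n(x)=(f^n)'(x)$. This is a power of the multiplier of $x$, and $\lambda_n(\tau x)=\tau\lambda_n(x)$ for $\tau\in G_K$.

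For each place $v$ of $K$ we fix an embedding $\Qbar\to\C_v$ inducing $v$, with $\abs\cdot_v$ extending a standard absolute value of $\Q$. We put $n_v=[K_v:\Q_v]/[K:\Q]$. If $v$ is finite, $\pi$ is a uniformizer of $K_v$ and $k_v$ is its residue field. The chordal distance is then
\[\delta_v(x,y)=\abs{X\wedge Y}_v,\qquad X\wedge Y=X_0Y_1-X_1Y_0,\]
where $X,Y$ are homogeneous coordinates of $x,y$ of maximum norm $1$. A bar over a map or a form denotes its reduction. A form is \emph{primitive} if its coefficients are integral and its reduction is nonzero.

Constants implied by $\ll$ may depend on $f$, $K$ and other fixed data, but never on $n$, $N$ or $j$.

\subsection{The Berkovich line}\label{subsec:berk}

Let $v$ be a finite place. The following facts can be found in \cite{brbook,benedetto,frl10}. We denote the Gauss point by $\zeta$. A nonconstant rational map $U$ has good reduction, that is $\deg\bar U=\deg U$, if and only if $U^{-1}(\zeta)=\{\zeta\}$.

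The equilibrium measure $\mu_v$ of $f$ is mixing, satisfies $f^*\mu_v=d\mu_v$, and has support $\cJ_f$. It is a point mass if $f$ has potential good reduction, and it has no atoms otherwise. The iterated preimages of a point of $\cJ_f$, or of a type~II point, equidistribute to $\mu_v$. In particular:
\begin{equation}\label{eq:invariant}
\parbox{.85\textwidth}{if $\Sigma$ is a nonempty finite set of type~II points and $f^{-1}(\Sigma)=\Sigma$, then $\Sigma$ is a single point and $\Sigma=\cJ_f$.}
\end{equation}
Indeed, each point of $\Sigma$ is then totally invariant under an iterate of $f$.

Each component of the preimage of a connected open set maps onto that set. Segments can be lifted: if $f(a')=a$, then every segment $[a,b]$ is the homeomorphic image of a segment $[a',b']$. The lift can be taken in any direction at $a'$ which maps to the direction of $b$. Along a lift, $f$ is piecewise affine for the hyperbolic distance, with slopes in $\{1,\dots,d\}$. The slope is constant on a sufficiently small initial segment in any given direction at any given point.

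For a segment $\gamma$ with type~II endpoints, we denote by $A(\gamma)$ the open annulus formed by the points that retract to the interior of $\gamma$.

\subsection{Energy and equidistribution}

For every place $v$, let $G_v(x,y)$ be the normalized Arakelov--Green function of $f$, see \cite{br06,brbook}. For a finite set $Z\sub\PP(\C_v)$ put
\[E_v(Z)=\sum_{x\ne y\in Z}G_v(x,y).\]
We use the following properties.
\begin{enumerate}
\item[(G1)] $\sum_vn_v\sum_{Z\in\cZ}E_v(Z)=0$ for every finite $G_K$-stable family $\cZ$ of finite subsets of $\PP(\Qbar)$. This is the product formula.
\item[(G2)] If $f$ has good reduction at $v$, then $G_v=-\log\delta_v\ge0$.
\item[(G3)] $E_v(Z)\ge-A_v\abs Z\log\abs Z$ for a constant $A_v\ge0$, by \cite{baker}.
\item[(G4)] At the place $\infty$ given by $K\sub\C$, the function $G_\infty$ is continuous with values in $(-\infty,+\infty]$. The measure of maximal entropy $\mu$ is the only probability measure $\nu$ on $\PP(\C)$ with $\iint G_\infty\,d\nu\,d\nu\le0$.
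\end{enumerate}

\begin{lemma}\label{lemma:energy}
Fix a place $v$. If $\cZ$ is a finite $G_K$-stable family of subsets of $\PP(\Qbar)$, each with $N$ elements, then
\[\sum_{Z\in\cZ}\max\{E_v(Z),0\}\ll\abs\cZ\,N\log N,\]
with a constant independent of $\cZ$.
\end{lemma}
\begin{proof}
By (G2) we may take $A_w=0$ for almost all places $w$. By (G1),
\[\sum_wn_w\sum_{Z\in\cZ}\big(E_w(Z)+A_wN\log N\big)=\Big(\sum_wn_wA_w\Big)\abs\cZ\,N\log N.\]
By (G3), each term in parentheses on the left is at least $\max\{E_w(Z),0\}$.
\end{proof}

We also need a special case of the quantitative equidistribution theorem of Favre and Rivera-Letelier \cite[Th\'eor\`eme~7]{frl06}. The test functions below have uniformly bounded Lipschitz constants and Dirichlet norms.

\begin{theorem}\label{theo:frl}
Fix a finite place $v$ and $R>0$. There is a constant $C$ with the following property. Let $\gamma$ be a segment with type~II endpoints, contained in the hyperbolic ball of radius $R$ about $\zeta$. Let $\varphi$ be a piecewise affine $1$-Lipschitz function on $\gamma$, extended to the Berkovich line by retraction. Then every finite $G_K$-stable set $Z$ of at least two periodic points satisfies
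\[\Big\lvert\frac1{\abs Z}\sum_{x\in Z}\varphi(x)-\int\varphi\,d\mu_v\Big\rvert\le C\Big(\frac{\log\abs Z}{\abs Z}\Big)^{1/2}.\]
\end{theorem}

\subsection{Fluctuations of the derivative}

Let $\norm{f'}$ be the norm of the derivative in the spherical metric of $\PP(\C)$, and let $\chi=\int\log\norm{f'}\,d\mu$. The next result combines the central limit theorem of Przytycki, Urba\'nski and Zdunik~\cite{puz} with Zdunik's description of the case of zero variance~\cite{zdunik90}; see also~\cite{zdunik14}.

\begin{theorem}\label{theo:clt}
If $f$ is nonexceptional, then the distribution under $\mu$ of the function $m^{-1/2}(\log\norm{(f^m)'}-m\chi)$ converges, as $m\to\infty$, to a centered normal distribution of positive variance.
\end{theorem}

\subsection{Periodic curves}

\begin{definition}
A nonexceptional map $g\in\C(z)$ is \emph{plain} if every irreducible curve in $\PP\times\PP$ which is periodic under $(g,g)$, and is not a vertical or horizontal line, is the image of a map $t\mapsto(U_1(t),U_2(t))$, where $U_1,U_2$ are nonconstant rational maps commuting with an iterate of $g$.
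\end{definition}

Pakovich proved that a map which is not a generalized Latt\`es map is plain, and that every nonexceptional map is a quotient of such a map \cite[Theorem~1.2, \S2.3 and \S4]{pakovich}. We record this as follows.

\begin{theorem}\label{theo:pakovich}
For every nonexceptional $f\in\C(z)$ there are a plain map $g$ and a nonconstant rational map $\theta$ such that $\theta\circ g=f\circ\theta$.
\end{theorem}

If $g^n(x)=x$ and $e\le\deg\theta$ is the local degree of $\theta$ at $x$, then comparing leading terms gives
\begin{equation}\label{eq:semi}
\big((g^n)'(x)\big)^e=(f^n)'(\theta(x)).
\end{equation}
By McMullen's theorem~\cite{mcmullen}, a nonexceptional map with algebraic multipliers is conjugate to a map in $\Qbar(z)$, since its images under $\mathrm{Aut}(\C/\Qbar)$ fall into finitely many conjugacy classes. So if $f\in\Qbar(z)$, we may take $g\in\Qbar(z)$. Then $\theta\in\Qbar(z)$ too, because it sends periodic points to periodic points.

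Finally we recall Ritt's theorem~\cite{ritt}: a rational map of degree $\ge2$ which commutes with a nonexceptional map shares an iterate with it.

\section{Periodic Points with the Same Multiplier}\label{sec:level}

For $x\in\Fix_n$ we define the \emph{level set} of $x$ by
\[Z_n(x)=\{y\in\Fix_n\mid\lambda_n(y)=\lambda_n(x)\}.\]
The map $f$ permutes the points of each level set, and $G_K$ permutes the level sets. For $\e>0$ consider the $G_K$-stable set
\[X_n(\e)=\{x\in\Fix_n\mid\abs{Z_n(x)}\le d^{\e n}\}.\]
A point $x$ of $X_n(\e)$ has degree at most $d^{\e n}$ over any field containing $K$ and $\lambda_n(x)$.

\begin{proposition}\label{prop:level}
If $f$ is nonexceptional and $\e>0$, then $\abs{X_n(\e)}\ge d^{(1-\e)n}$ for infinitely many $n$.
\end{proposition}

As in Huguin's proof~\cite{huguin}, we use that a union of cycles with large multipliers cannot be equidistributed. Here this is applied to all the level sets at once, so we have to count such cycles. The following lemma does so by the method of \cite{lyubich,zdunik14}.

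\begin{lemma}\label{lemma:large}
If $f$ is nonexceptional and $\e>0$, then there is $m\ge1$ such that, for every multiple $n$ of $m$, at least $d^{(1-\e)n}$ points $x\in\Fix_n$ satisfy
\begin{equation}\label{eq:large}
\log\abs{\lambda_n(x)}\ge n(\chi+1/m).
\end{equation}
\end{lemma}
\begin{proof}
The measure $\mu$ has no atoms. So, in an affine chart containing the critical values of $f^6$, we can join these values to a suitable point by straight segments of measure zero. The complement $\Omega$ of the segments is simply connected, and $\mu(\Omega)=1$.

Let $b_m$ be the number of holomorphic inverse branches of $f^m$ on $\Omega$. Their images are disjoint, so at most $2d-2$ of them contain a critical value of $f$. Hence $b_6=d^6$ and $b_{m+1}\ge d(b_m-2d+2)$. For $m\ge6$ this gives
\[b_m\ge(1-2d^{-5})d^m\ge0.9\,d^m.\]

Choose Jordan domains $\Delta'\Subset\Delta\Subset\Omega$ with $\mu(\Delta')\ge0.9$. For each branch $\phi$ we have $\mu(\phi(\Delta'))=d^{-m}\mu(\Delta')$, so the union of these sets has measure at least $0.81$. By Theorem~\ref{theo:clt}, the set
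\[B_m=\{z\mid\log\norm{(f^m)'(z)}\ge m\chi+m^{1/3}\}\]
has measure at least $0.49$ for large $m$. Thus the union meets $\Delta'\cap B_m$ in a set of measure at least $0.2$. It follows that $\phi(\Delta')$ meets $\Delta'\cap B_m$ for at least $d^m/5$ branches $\phi$.

Since $\Omega$ meets the Julia set, the inverse branches form a normal family whose limits as $m\to\infty$ are constant \cite[\S9.2]{beardon}. By this and Koebe's distortion theorem, for large $m$ the selected branches satisfy
\[\phi(\overline\Delta)\sub\Delta\quad\text{and}\quad\norm{\phi'}\le e^{-m\chi-1}\text{ on }\Delta.\]
Fix such an $m$ with $d^{\e m}\ge5$. Each composition of $n/m$ selected branches has a fixed point in $\Delta$, which lies in $\Fix_n$ and satisfies (\ref{eq:large}). Distinct compositions have disjoint images, and there are at least $(d^m/5)^{n/m}\ge d^{(1-\e)n}$ of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
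Let $m$ be given by Lemma~\ref{lemma:large} for $\e/2$. We claim that there are $\kappa>0$ and $N_0$ such that every finite set $Z\sub\PP(\C)$ with $\abs Z\ge N_0$ and
\begin{equation}\label{eq:average}
\frac1{\abs Z}\sum_{x\in Z}\log\norm{f'(x)}\ge\chi+\frac1m
\end{equation}
satisfies $E_\infty(Z)\ge\kappa\abs Z^2$.

Otherwise there are sets $Z_j$ satisfying (\ref{eq:average}), with $\abs{Z_j}\to\infty$ and $E_\infty(Z_j)\le\abs{Z_j}^2/j$, whose uniform measures converge to a measure $\nu$. Then $\iint\min\{G_\infty,M\}\,d\nu\,d\nu\le0$ for every $M$, so $\nu=\mu$ by (G4). Since $\log\norm{f'}$ is upper semicontinuous, (\ref{eq:average}) gives $\chi\ge\chi+1/m$. This proves the claim.

Call a level set \emph{large} if its points satisfy (\ref{eq:large}). A large level set is permuted by $f$, so it satisfies (\ref{eq:average}). Let $\cZ_N$ be the family of all level sets in $\Fix_n$ with exactly $N\ge N_0$ elements. By the claim and Lemma~\ref{lemma:energy}, the large members of $\cZ_N$ contain $\ll\abs{\cZ_N}\log N$ points in total. Hence, for large $n$, the number of points outside $X_n(\e)$ which satisfy (\ref{eq:large}) is
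\[\ll n\sum_{N>d^{\e n}}\abs{\cZ_N}\ll n\,d^{(1-\e)n}.\]
When $m$ divides $n$, at least $d^{(1-\e/2)n}$ points satisfy (\ref{eq:large}). The proposition follows.
\end{proof}

\section{Frobenius Elements and Periodic Points}\label{sec:frobenius}

In this section $f$ is plain, $v$ is a finite place where $f$ has good reduction, and $\bar f$ is not purely inseparable. We drop $v$ from the notation for $\abs\cdot_v$ and $\delta_v$. We fix an element $\sigma$ of the decomposition group $\Gal(\overline{K_v}/K_v)\sub G_K$ which acts on the residue field by $z\mapsto z^q$, where $q>1$ is a power of $\abs{k_v}$.

\begin{definition}
Let $Y_n(\sigma)$ be the set of points $x\in\Fix_n$ such that, with $N=d^{n/25}$,
\begin{enumerate}
\item[(a)] the set $\{\tau^{-1}\sigma\tau x\mid\tau\in G_K\}$ has at most $N$ elements;
\item[(b)] every place of $K(x)$ above $v$ has ramification index at most $N$ over $K$.
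\end{enumerate}
\end{definition}

The set $Y_n(\sigma)$ is stable under $G_K$ and under $f$.

\begin{proposition}\label{prop:frobenius}
For all large $n$ we have $\abs{Y_n(\sigma)}\le d^{5n/6}$.
\end{proposition}

The use of Frobenius congruences to bound heights in abelian extensions goes back to Amoroso and Dvornicich~\cite{amodvo} and, with auxiliary polynomials, to Amoroso and Zannier~\cite{amozan}. We will place many of the pairs $(x,\sigma x)$ on a single auxiliary curve, then on its periodic components, and then show that these components cannot contain so many pairs. Each step requires a lemma.

\subsection{The auxiliary curve}

\begin{lemma}\label{lemma:auxiliary}
For every large real number $N$ there is a curve $\cC\sub\PP\times\PP$, defined over $K$ and of degree at most $dN^5$ in each variable, with the following property. Suppose that $x,y$ are periodic points and that
\begin{equation}\label{eq:close}
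\delta(\tau y,(\tau x)^q)\le\abs\pi^{1/N}
\end{equation}
for a set of $\tau\in G_K$ of measure at least $1/(2N)$. Then $(x,y)\in\cC$.
\end{lemma}
\begin{proof}
Let $F=(F_0,F_1)$ be a homogeneous lift of $f$ over $K$ with $v$-integral coefficients and unit resultant. Choose $r$ with $N^5\le d^r<dN^5$, and put $D=d^r-1$. Consider the $d^r$ forms of degree $D$ given by
\[M(X)=\prod_{i=0}^{r-1}m_i(F^i(X)),\]
where each $m_i$ is a monomial of degree $d-1$ in two variables and $F^i$ is the $i$-th iterate of $F$.

These forms are linearly independent. By induction on $r$, it suffices to see that a relation $\sum_iP_iF_0^iF_1^{k-i}=0$, with forms $P_i$ of degree $d-1$, is trivial. If $i$ is minimal with $P_i\ne0$, then $F_0$ divides $P_i$, which is impossible.

Put $X^q=(X_0^q,X_1^q)$ and $\Lambda(X,Y)=Y\wedge X^q$. Let $T=\lfloor cd^{r/2}\rfloor$, where $c>0$ is small. The forms of bidegree $(D,D)$ over the valuation ring of $K_v$ constitute a free module of rank $d^{2r}$. Since $\Lambda^T$ is primitive, the quotient by the multiples of $\Lambda^T$ is free, of rank
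\[d^{2r}-(d^r-qT)(d^r-T)\le(q+1)Td^r.\]
Modulo $\pi^T$ this quotient has at most $\abs{k_v}^{(q+1)T^2d^r}$ elements. This is less than $2^{d^{2r}}$ for a suitable $c$ depending only on $q$ and $v$. So two different sums of distinct products $M(X)M'(Y)$ have the same image. Their difference $s(X,Y)$ is a nonzero combination of these products with coefficients in $\{0,\pm1\}$, and it belongs to the ideal $(\pi^T,\Lambda^T)$. Let $\cC=\{s=0\}$.

Let $X,Y\in\Qbar^2$ be coordinates of $x,y$. At every place $w$,
\[\abs{s(X,Y)}_w\le c_w\prod_{i=0}^{r-1}\big(\norm{F^i(X)}_w\norm{F^i(Y)}_w\big)^{d-1},\]
where $c_w=d^{2r}$ if $w$ is Archimedean and $c_w=1$ otherwise. At $v$, good reduction shows that the product on the right is $\norm X_v^D\norm Y_v^D$. Since $s\in(\pi^T,\Lambda^T)$, we may therefore take
\[c_v=\max\{\abs\pi,\delta(y,x^q)\}^T.\]

Suppose that $s(X,Y)\ne0$. Apply these bounds to all the conjugates of $(X,Y)$ and use the product formula. Writing $h$ for the Weil height, we obtain from (\ref{eq:close}) that
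\[\frac{n_vT\log\abs\pi^{-1}}{2N^2}\le2r\log d+(d-1)\sum_{i=0}^{r-1}\big(h(f^i(x))+h(f^i(y))\big).\]
Periodic points have bounded height, so the right side is $\ll\log N$. The left side is $\gg N^{1/2}$. This is a contradiction for large $N$.
\end{proof}

\subsection{Periodic components}

Write $\Phi=(f,f)$.

\begin{lemma}\label{lemma:bezout}
Let $\cC\sub\PP\times\PP$ be a curve of degree at most $D$ in each variable, and let $S\sub\cC$ be a finite set permuted by $\Phi$. Then all but at most $4dD^3$ points of $S$ lie on $\Phi$-periodic irreducible components of $\cC$.
\end{lemma}
\begin{proof}
Let $\cC'$ be the union of the components $V$ of $\cC$ with $\Phi(V)\not\sub\cC$. It has no component in common with $\Phi^{-1}(\cC)$, which contains $S$. By B\'ezout's theorem, $\abs{S\cap\cC'}\le2dD^2$. Hence all but at most $4dD^3$ points $z\in S$ satisfy $\Phi^i(z)\notin\cC'$ for $0\le i<2D$.

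Let $V$ be a component through such a point $z$. Then $V,\Phi(V),\dots,\Phi^{2D}(V)$ are all components of $\cC$. There are at most $2D$ components, so $\Phi^{2D}(V)$ is periodic. It contains $\Phi^{2D}(z)$, and $\Phi^{2D}$ permutes $S$.
\end{proof}

\begin{lemma}\label{lemma:nolift}
Let $V$ be an irreducible $\Phi$-periodic curve over $\Qbar$, not a vertical or horizontal line, and let $P(X,Y)$ be a primitive equation of $V$ over $\C_v$. Then the form $P(X,X^q)$ is primitive.
\end{lemma}
\begin{proof}
Parametrize $V$ by maps $U_1,U_2$ commuting with an iterate $f^k$. They send periodic points to periodic points, so they are defined over $\Qbar$. Since $f^{-1}(\zeta)=\{\zeta\}$, the set $U_i^{-1}(\zeta)$ equals its preimage under $f^k$. By (\ref{eq:invariant}) it is $\{\zeta\}$, so $U_i$ has good reduction.

Choose integral homogeneous lifts of $U_1,U_2$ with unit resultant. The form
\[\Res_t\big(X\wedge U_1(t),\,Y\wedge U_2(t)\big)\]
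vanishes exactly on $V$, and its reduction vanishes exactly on the image $\bar V$ of $(\bar U_1,\bar U_2)$. So this form is a unit times a power of $P$, and the zero set of $\bar P$ is the irreducible curve $\bar V$.

Suppose that $P(X,X^q)$ is not primitive. Then $\bar V$ is the graph of $z\mapsto z^q$, that is, $\bar U_2(t)=\bar U_1(t)^q$. Therefore $\deg U_2=q\deg U_1$, while $\bar U_1$ and $\bar U_2$ have the same separable degree.

Write the separable degree of $\bar f$ as $d^\alpha$, where $\alpha>0$ by hypothesis. By Ritt's theorem, $U_i$ has degree one or shares an iterate with $f$. In both cases the separable degree of $\bar U_i$ is $(\deg U_i)^\alpha$. Hence $q^\alpha=1$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:frobenius}}

Put $N=d^{n/25}$ and $Y_n=Y_n(\sigma)$. We first check that
\begin{equation}\label{eq:congruence}
\delta(\sigma x,x^q)\le\abs\pi^{1/N}\quad\text{for all }x\in Y_n.
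\end{equation}
Choose a point $\omega$, unramified over $K_v$, with the same reduction as $x$. Then $\delta(\sigma\omega,\omega^q)\le\abs\pi$, and $\delta(x,\omega)\le\abs\pi^{1/N}$ by (b). Neither $\sigma$ nor $z\mapsto z^q$ increases distances, so (\ref{eq:congruence}) follows.

For $x\in Y_n$ let $\beta(x)$ be the measure of $\{\tau\in G_K\mid\tau\sigma x=\sigma\tau x\}$, and put
\[S=\{(x,\sigma x)\mid x\in Y_n,\ \beta(x)\ge1/(2N)\}.\]
Since $f$ permutes $Y_n$ and commutes with $G_K$, the map $\Phi$ permutes $S$.

We claim that $\abs S\ge\abs{Y_n}/2$. Fix $x\in Y_n$. By (a), the map $\rho\mapsto\rho^{-1}\sigma\rho x$ on $G_K$ has at most $N$ nonempty fibers, and $\beta(\rho x)$ is the measure of the fiber containing $\rho$. The fibers of measure less than $1/(2N)$ have total measure at most $1/2$. So at least half of the conjugates of $x$ contribute to $S$, which proves the claim.

Let $(x,y)\in S$ and suppose that $\tau\sigma x=\sigma\tau x$. Then (\ref{eq:congruence}), applied to $\tau x$, is the inequality (\ref{eq:close}). By Lemma~\ref{lemma:auxiliary}, for large $n$ the set $S$ lies on a curve $\cC$ of degree at most $D=\lfloor dN^5\rfloor$ in each variable. A vertical or horizontal line contains at most one point of $S$. So, by Lemma~\ref{lemma:bezout}, all but $\ll D^3$ points of $S$ lie on components $V$ of $\cC$ to which Lemma~\ref{lemma:nolift} applies.

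Let $P$ be a primitive equation of such a component, and let $a_1,\dots,a_l\in\PP(\C_v)$ be the zeros of $P(X,X^q)$, with multiplicity. The sum of the numbers $l$ over all these components is at most $(q+1)D$. Let $(x,y)\in S\cap V$, and take coordinates $X$ of $x$ of norm $1$. Since $P(X,X^q)$ is primitive and $P$ is integral and vanishes at $(x,y)$, we have
\[\prod_{i=1}^l\delta(x,a_i)=\abs{P(X,X^q)}\le\delta(y,x^q)\le\abs\pi^{1/N}.\]
Hence all these points $x$ lie in a union of at most $(q+1)D$ closed balls of radius $\abs\pi^\eta$, where $\eta^{-1}=(q+1)DN$.

Suppose that one of these balls contains $M$ points of $\Fix_n$. By (G2) and Lemma~\ref{lemma:energy},
\[M(M-1)\,\eta\log\abs\pi^{-1}\le E_v(\Fix_n)\ll nd^n.\]
Thus $M\ll(nd^nDN)^{1/2}$. Altogether,
\[\abs{Y_n}\ll D^3+D(nd^nDN)^{1/2}\ll N^{15}+N^8n^{1/2}d^{n/2}\ll n^{1/2}d^{41n/50}.\]
Since $41/50<5/6$, the proposition follows.\qed

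\section{Multipliers in an Abelian Extension}\label{sec:abelian}

To apply Proposition~\ref{prop:frobenius} we have to control ramification. An abelian extension may be highly ramified at one given place, but not at many given places simultaneously.

\begin{lemma}\label{lemma:ramification}
Let $v_1,\dots,v_b$ be finite places of $K$ with distinct residue characteristics, and let $M/K$ be a finite abelian extension. For some $i$, the ramification index of $v_i$ in $M$ is at most $\abs{k_{v_i}}\,[M:K]^{1/b}$.
\end{lemma}
\begin{proof}
Write the ramification index of $v_i$ as $t_iw_i$, where $w_i$ is a power of the residue characteristic and $t_i$ is prime to it. Since $M/K$ is abelian, $t_i$ divides $\abs{k_{v_i}}-1$. The numbers $w_i$ are pairwise coprime divisors of $[M:K]$, so their product is at most $[M:K]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:abelian}]
It suffices to prove the second statement. If it fails, then
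\begin{equation}\label{eq:hypothesis}
[\Kab(\lambda_n(x)):\Kab]\ll d^{n/50}
\end{equation}
for all $n$ and all fixed points $x$ of $f^n$. This bound is preserved when we enlarge $K$. By (\ref{eq:semi}) it also passes to the map $g$ of Theorem~\ref{theo:pakovich}. So we may assume that $f$ is plain and has coefficients in $K$.

Choose places $v_1,\dots,v_{200}$ of good reduction whose residue characteristics are distinct and do not divide $d$. At each of them $\bar f$ is separable. Let $\sigma_i$ be an element of the decomposition group of $v_i$ which lifts the Frobenius automorphism.

Let $x\in X_n(1/200)$ and $H=\Gal(\Qbar/\Kab)$. By (\ref{eq:hypothesis}),
\[\abs{Hx}=[\Kab(x):\Kab]\ll d^{n/50+n/200}=d^{n/40}.\]
Every conjugate of $\sigma_i$ lies in $\sigma_iH$. So, for large $n$, the point $x$ satisfies condition~(a) for every $\sigma_i$.

Let $M=K(x)\cap\Kab$. Then $[K(x):M]=\abs{Hx}$ and $[M:K]\le d^n+1$. By Lemma~\ref{lemma:ramification} there is $i$ such that every place of $K(x)$ above $v_i$ has ramification index
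\[\ll d^{n/40+n/200}=d^{3n/100}.\]
For large $n$ this is condition~(b) at $v_i$.

We have shown that $X_n(1/200)\sub\bigcup_iY_n(\sigma_i)$ for all large $n$. Proposition~\ref{prop:frobenius} gives $\abs{X_n(1/200)}\le200\,d^{5n/6}$, which contradicts Proposition~\ref{prop:level}.
\end{proof}

Corollary~\ref{cor:cyclotomic} follows by taking $K=\Q$.

\section{Multipliers in a $p$-adic Field}\label{sec:padic}

In this section $v$ is the place of $K$ given by the fixed embedding $\Qbar\to\C_p$. A \emph{repelling point} is a periodic point in $\PP(\C_p)$ whose multiplier has $p$-adic absolute value greater than $1$. We will use that $\Q_p$ has finitely many extensions of each degree.

Maps with potential good reduction will be handled by Proposition~\ref{prop:frobenius}. The other maps are divided according to whether they have a repelling point.

\subsection{Maps with a repelling point}

Here the argument is local. It uses periodic points near homoclinic orbits, as in \cite{evs,jixie}.

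\begin{proposition}\label{prop:repelling}
Suppose that $f$ has a repelling point and that its multipliers lie in a finite extension $L$ of $\Q_p$. Then $\cJ_f\sub\PP(L')$ for a finite extension $L'$ of $L$.
\end{proposition}
\begin{proof}
By a theorem of B\'ezivin~\cite{bezivin}, once there is one repelling point, such points are dense in the infinite set $\cJ_f\cap\PP(\C_p)$. So there is a repelling point $z_0$ which is not in the forward orbit of any critical point. Passing to an iterate and enlarging $L$, we may assume that $f\in L(z)$ and that $z_0\in\PP(L)$ is fixed, with multiplier $a$.

Let $\psi\colon\C_p\to\PP(\C_p)$ be a Poincar\'e function at $z_0$. Thus $\psi$ is meromorphic, $\psi(0)=z_0$ and $\psi(au)=f(\psi(u))$. It maps a small open ball $B$ about $0$ isomorphically onto a ball, and we normalize it so that this isomorphism and its inverse are given by power series over $L$.

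The iterated preimages of $z_0$ accumulate at every point of $\cJ_f$. Hence the set $W=\psi^{-1}(z_0)\setminus\{0\}$ is nonempty. It is infinite because $aW\sub W$, and its elements are algebraic over $L$. By the choice of $z_0$, the map $\psi$ is unramified at each $w\in W$. So there is an analytic germ $\eta_w$ at $0$ with
\[\eta_w(0)=w,\qquad\eta_w'(0)\ne0,\qquad\psi\circ\eta_w=\psi.\]

We claim that some $\eta_w$ is not affine. Otherwise the group of affine maps preserving $\psi$ is infinite. It contains no translation by $t\ne0$, because $t\Z$ is infinite and bounded, while a fiber of $\psi$ has finitely many points in each ball. So the group is abelian, and its elements have a common fixed point. But then its order is at most the local degree of $\psi$ at that point. This proves the claim.

Fix $w_0\in W$ such that $\eta=\eta_{w_0}$ is not affine, and write
\[\eta'(u)/\eta'(0)=1+cu^l+\cdots,\qquad c\ne0,\quad l\ge1.\]
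Let $w\in W$. For large $i$ and $j$, the map
\[T_{ij}(u)=a^{-j}\eta_w(a^{-i}\eta(u))\]
is a contraction of a fixed small ball about $0$. Let $u_{ij}$ be its fixed point. Since $f^{i+j}\circ\psi\circ T_{ij}=\psi$, the point $\psi(u_{ij})$ is fixed by $f^{i+j}$, with derivative $1/T_{ij}'(u_{ij})$. Therefore
\[\eta_w'(a^{-i}\eta(u_{ij}))\,\eta'(u_{ij})\in L.\]
As $i\to\infty$ we have $u_{ij}\to a^{-j}w$, so $\eta_w'(0)\eta'(a^{-j}w)\in L$. Letting $j\to\infty$ gives $\eta_w'(0)\eta'(0)\in L^\times$. Dividing, we find
\[cw^l=\lim_{j\to\infty}a^{jl}\Big(\frac{\eta'(a^{-j}w)}{\eta'(0)}-1\Big)\in L.\]
Hence $(w/w_0)^l\in L$ for all $w\in W$, and $W$ lies in a finite extension $L'$ of $L$.

It follows that every iterated preimage of $z_0$ in $\psi(B)$ lies in the compact set $\PP(L')$. So $\cJ_f\cap\cD\sub\PP(L')$, where $\cD$ is the open Berkovich ball determined by $\psi(B)$. Every point of $\cJ_f$ has an iterated preimage in $\cJ_f\cap\cD$, and the proposition follows.
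\end{proof}

\subsection{Maps without repelling points}

\begin{proposition}\label{prop:norepelling}
Suppose that $f$ has neither potential good reduction nor a repelling point. Then there is $c>0$ such that, for large $n$, every $G_K$-stable set $X\sub\Fix_n$ with $\abs X\ge d^{n/2}$ contains a point $x$ with $[\Q_p(x):\Q_p]\ge d^{cn}$.
\end{proposition}

Trucco \cite[\S6]{trucco} bounds the algebraic degree of Julia points of tame polynomials from below by the denominators of hyperbolic distances, which grow under ramified pullback. We use the same principle. The following lemma provides the short distances for a general rational map; compare the construction of fixed points in \cite{rivera}.

\begin{lemma}\label{lemma:ray}
Under the hypotheses of Proposition~\ref{prop:norepelling}, there are $m\ge1$ and consecutive segments $\gamma_j=[a_j,a_{j+1}]$, $j\ge0$, of an arc, with type~II endpoints, such that:
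\begin{enumerate}
\item $f^m$ maps $\gamma_{j+1}$ homeomorphically onto $\gamma_j$.
\item $\mu_v(A(\gamma_0))>0$.
\item The hyperbolic length of $\gamma_j$ is $\ll2^{-j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The measure $\mu_v$ has no atoms, so $\cJ_f$ has no isolated points. Choose a type~II point $a_0$ such that two components $\cD_1,\cD_2$ of its complement meet $\cJ_f$.

For $i=1,2$ take distinct points $\xi,\xi'\in\cJ_f\cap\cD_i$, named so that $\xi'\notin[a_0,\xi]$. Take a type~II point $b_i$ in the interior of $[a_0,\xi']$ and outside $[a_0,\xi]$. Let $\cD_i'\sub\cD_i$ be the open ball with boundary $b_i$ containing $\xi'$. Then $\cD_i'$ and $A([a_0,b_i])$ both meet $\cJ_f$, so both have positive measure.

By mixing, there is $m$ such that each of $f^{-m}(\cD_1)$ and $f^{-m}(\cD_2)$ meets both $\cD_1'$ and $\cD_2'$. Choose $t(i)\in\{1,2\}$ with $f^m(b_i)\notin\cD_{t(i)}$. Then $f^{-m}(\cD_{t(i)})$ meets $\cD_i'$ and omits its boundary, so it has a component inside $\cD_i'$. For some $i$ we have $t(t(i))=i$. After doubling $m$, we obtain a component $U$ of $f^{-m}(\cD_i)$ contained in $\cD_i'$.

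Let $a_1$ be the point of $\overline U$ closest to $a_0$. It lies in $\partial U$, so $f^m(a_1)=a_0$. The segment $\gamma_0=[a_0,a_1]$ contains $[a_0,b_i]$, which gives (2). Let $\gamma_1=[a_1,a_2]$ be a lift of $\gamma_0$ by $f^m$ starting at $a_1$ in the direction of $U$. Inductively, let $\gamma_{j+1}$ be a lift of $\gamma_j$ starting at $a_{j+1}$. The segments $\gamma_0$ and $\gamma_1$ meet only at $a_1$. By induction $\gamma_j$ and $\gamma_{j+1}$ meet only at $a_{j+1}$, since an overlap would map to an overlap. So the segments form an arc, and (1) holds.

The points $a_j$ converge to a fixed point $a_\infty$ of $f^m$. Along the arc, near $a_\infty$, the map $f^m$ has a constant integer slope $s\ge1$. If $s=1$, then the lengths of the $\gamma_j$ are eventually equal to some $\ell>0$. The arc then has infinite length, so $a_\infty\in\PP(\C_p)$, and $\abs{(f^m)'(a_\infty)}_v=e^\ell>1$. This is excluded by hypothesis. Hence $s\ge2$, which gives (3).
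\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norepelling}]
Choose a segment $\gamma_0'$ in the interior of $\gamma_0$, with type~II endpoints, such that $\mu_v(A(\gamma_0'))>0$. Let $\gamma_j'\sub\gamma_j$ be its lift by $f^{mj}$. The component of $f^{-mj}(A(\gamma_0'))$ containing the interior of $\gamma_j'$ omits the endpoints of $\gamma_j'$, so it lies in $A(\gamma_j')$. It maps onto $A(\gamma_0')$, and therefore
\[\mu_v(A(\gamma_j'))\ge d^{-mj}\mu_v(A(\gamma_0')).\]

Let $\varphi_j$ be the function on $\gamma_j$ giving the distance to the nearer endpoint, extended by retraction. It is nonnegative and vanishes outside $A(\gamma_j)$. Since the slopes of $f^{mj}$ are at most $d^{mj}$, we have $\varphi_j\gg d^{-mj}$ on $A(\gamma_j')$. Thus
\[\int\varphi_j\,d\mu_v\gg d^{-2mj}.\]
The arc has finite length, so Theorem~\ref{theo:frl} applies uniformly in $j$. It shows that the average of $\varphi_j$ over $X$ differs from this integral by $\ll n^{1/2}d^{-n/4}$. Hence, for large $n$, the set $X$ meets $A(\gamma_j)$ for every $j\le n/(10m)+4$.

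Put $j=\lfloor n/(10m)\rfloor$ and choose $x_i\in X\cap A(\gamma_{j+i})$ for $1\le i\le4$. These points retract to four distinct points $r_1,\dots,r_4$ of the arc, in this order. The hyperbolic distance between $r_2$ and $r_3$ is
\[\log\left\lvert\frac{(x_1-x_3)(x_2-x_4)}{(x_1-x_2)(x_3-x_4)}\right\rvert_v.\]
This number is positive and $\ll2^{-j}$. It is also an integer multiple of $(\log p)/e$, where $e$ is the ramification index of $\Q_p(x_1,\dots,x_4)$ over $\Q_p$. Therefore
\[\prod_{i=1}^4[\Q_p(x_i):\Q_p]\ge e\gg2^{n/(10m)},\]
and one of the $x_i$ has the required degree.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:padic}}

We first show that each of the three conditions is sufficient. In case~(\ref{item:exc}) the multipliers lie in a number field.

In case~(\ref{item:alg}), enlarge $L$ so that $f\in L(z)$. The repelling points lie in $\cJ_f$, so their multipliers lie in $L$. The other periodic points lie in the Fatou set, which is connected because $\cJ_f$ consists of classical points. By Rivera-Letelier's classification \cite[Chapter~9]{benedetto}, a fixed Fatou component is either the immediate basin of an attracting fixed point or an indifferent component, and the boundary of the latter consists of type~II points. So the Fatou set is an attracting basin, and it contains only one classical periodic point.

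In case~(\ref{item:frob}), after conjugating and enlarging $K$, we have good reduction and $\bar f(z)=M(z^d)$ with $M\in\mathrm{PGL}_2(k_v)$ and $d$ a power of $p$. Some iterate of $\bar f$ has the form $M'(z^{Q'})$, where $Q'$ is a power of $\abs{k_v}$ and $M'\in\mathrm{PGL}_2(k_v)$. Since $M'$ has finite order and commutes with $z^{Q'}$, a further iterate is $z^Q$ for a power $Q$ of $\abs{k_v}$. The fixed points of each $\bar f^n$ are simple, so reduction is injective on the periodic points of $f$.

Let $L$ be the unramified extension of $K_v$ whose residue field has $Q$ elements. If $x$ is periodic and $\tau\in\Gal(\overline L/L)$, then $\tau$ acts on the reduction of $x$ as an iterate of $z^Q$. So $\tau x$ has the same reduction as a point in the cycle of $x$, and is equal to that point. Hence the multiplier of $x$ lies in $L$.

Conversely, suppose that $f$ is nonexceptional and that its multipliers lie in a finite extension $L$ of $K_v$. Then
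\begin{equation}\label{eq:localdegree}
[L(x):L]\le d^{\e n}\quad\text{for all }x\in X_n(\e).
\end{equation}
If $f$ has a repelling point, then (\ref{item:alg}) holds by Proposition~\ref{prop:repelling}. If $f$ has neither a repelling point nor potential good reduction, take $\e<\min\{c,1/2\}$, with $c$ as in Proposition~\ref{prop:norepelling}. By Proposition~\ref{prop:level} we can apply Proposition~\ref{prop:norepelling} to $X_n(\e)$ for infinitely many $n$, and this contradicts (\ref{eq:localdegree}).

It remains to treat potential good reduction. After a conjugation over $\Qbar$, the map $f$ has good reduction. Take $g,\theta\in\Qbar(z)$ as in Theorem~\ref{theo:pakovich}. The set $\theta^{-1}(\zeta)$ equals its preimage under $g$, so it is a single point by (\ref{eq:invariant}). Conjugating $g$, we may assume that this point is $\zeta$. Then $g$ and $\theta$ have good reduction and $\bar\theta\circ\bar g=\bar f\circ\bar\theta$, so $\bar f$ and $\bar g$ have the same separable degree. By (\ref{eq:semi}) the multipliers of $g$ have bounded degree over $L$, so they lie in a finite extension of $L$. Enlarging $K$ and $L$, we may thus assume that $f$ is plain.

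Suppose that $\bar f$ is not purely inseparable, and let $\sigma\in\Gal(\overline L/L)$ lift the Frobenius automorphism. The set of all multipliers is $G_K$-stable and is fixed pointwise by $\sigma$. So it is fixed pointwise by every conjugate of $\sigma$ in $G_K$. Therefore $\tau^{-1}\sigma\tau x\in Z_n(x)$ for all $x\in\Fix_n$ and $\tau\in G_K$. Together with (\ref{eq:localdegree}), applied to the conjugates of $x$, this shows that
\[X_n(1/50)\sub Y_n(\sigma)\]
for large $n$. Propositions~\ref{prop:level} and~\ref{prop:frobenius} now contradict each other. Hence (\ref{item:frob}) holds.\qed

\medskip

For quadratic polynomials the classification takes the following explicit form.

\begin{corollary}
Let $a\in\Qbar\setminus\{0,\pm2,4\}$. The multipliers of $z^2+az$ lie in a finite extension of $\Q_p$ if and only if either $\abs a_p>1$, or $p=2$ and $\abs a_2<1$.
\end{corollary}
\begin{proof}
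The excluded values are those for which the map is exceptional. If $\abs a_p\le1$, the map has good reduction, so its Julia set is $\{\zeta\}$. The reduction is purely inseparable exactly when $p=2$ and $\abs a_2<1$. If $\abs a_p>1$, the map has two contracting inverse branches on the ball $\{\abs z_p\le\abs a_p\}$, both defined over $\Q_p(a)$. The Julia set is their attractor, so it lies in $\Q_p(a)$. Now apply Theorem~\ref{theo:padic}.
\end{proof}

\end{document}
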